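\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\CC}{\mathbb C}

\begin{document}

\title[Free entropy dimension and change of generators]{The non-microstates free entropy dimension is not an algebra invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

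\begin{abstract}
Voiculescu showed that the modified microstates free entropy dimension of a tuple depends only on the tracial $*$-algebra it generates, and Mineyev and Shlyakhtenko showed the same for the non-microstates dimension $\delta^*$ in the case of group algebras. We prove that $\delta^*$ is not an algebra invariant in general. Multiplying some of the variables by a scalar can raise it from almost $1$ to an arbitrarily large value, and invariance fails already for algebras with a single non-self-adjoint generator.
\end{abstract}

\maketitle

\section{Introduction}

The non-microstates free entropy, $\chi^*$, was defined by Voiculescu in \cite{Voi5}. Let $w=(w_1,\ldots,w_m)$ be self-adjoint elements of a tracial $W^*$-probability space, and let $s=(s_1,\ldots,s_m)$ be a standard semicircular family free from $w$. The dimension belonging to $\chi^*$ is
\begin{equation}\label{deltadef}
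\delta^*(w)=m+\limsup_{\epsilon\to0^+}\frac{\chi^*(w+\epsilon s)}{|\log\epsilon|}.
\end{equation}
For a non-self-adjoint operator one puts $\delta^*(Z)=\delta^*(\Re Z,\Im Z)$. The first non-trivial computations were made by Aagaard \cite{Aa}, who found the value $2$ for every DT-operator, and by Shlyakhtenko \cite{Sh2}.

The algebraic invariance problem asks whether $\delta^*(w)$ depends only on the unital algebra generated by $w$ and on the trace. For the microstates dimension $\delta_0$ this is a theorem of Voiculescu \cite{Voi7}. Mineyev and Shlyakhtenko \cite{MS} proved it for $\delta^*$ when the algebra is a group algebra. In general $\delta^*$ lies between two algebra invariants, the free Stein dimension of Charlesworth and Nelson \cite{CN} and the number $\Delta$ of Connes and Shlyakhtenko \cite{CS}.

The recently announced isomorphisms of the free group factors \cite{OA1} and of the semicircular $C^*$-algebras \cite{Sh3} exclude invariance at the level of von Neumann algebras and $C^*$-algebras. They apply equally to $\delta_0$, and so leave the algebraic problem open. The entropies $\chi$ and $\chi^*$ have also been separated \cite{OA2} (see also \cite{Je}), but a finite difference of entropies is not seen by (\ref{deltadef}). We show that algebraic invariance fails even for a diagonal linear change of variables.

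\begin{theorem}\label{main}
Let $n\in\mathbb N$ and $\epsilon>0$. There are self-adjoint elements $A_1,A_2,B_1,B_2,X_1,\ldots,X_n$ of a $II_1$-factor and a number $c>0$ such that
\begin{align*}
\delta^*(A_1,A_2,B_1,B_2,X_1,\ldots,X_n)&\leq 1+\epsilon,\\
\delta^*(A_1,A_2,B_1,B_2,cX_1,\ldots,cX_n)&\geq n-\epsilon.
\end{align*}
\end{theorem}

We also treat single operators, and the variant $\delta^\star\geq\delta^*$ from \cite{CS}, which is recalled in section \ref{dimsection}.

\begin{theorem}\label{single}
There are operators $Z_1,Z_2$ in a $II_1$-factor which generate the same unital $*$-algebra and satisfy $\delta^\star(Z_1)<\delta^*(Z_2)$.
\end{theorem}

Thus neither $\delta^*$ nor $\delta^\star$ is an algebra invariant on pairs of self-adjoint variables. Two is the least possible number, since one self-adjoint variable with distribution $\nu$ has $\delta^*=1-\sum_t\nu(\{t\})^2$ \cite{Voi2,Voi5}. We do not know whether our factors are Connes-embeddable.

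The examples are geometric series $B=\sum_{j\geq1}\lambda^jz^{(j)}$ and $X=\sum_{j\geq1}\lambda^jx^{(j)}$, together with $A=z^{(0)}$. Here the pair $z^{(j)}$ generates the $j$'th copy of a property (T) group, and $x^{(j)}$ is a free family in the same copy. We show that $z^{(j)}$, and with it $x^{(j)}$, can be recovered once $\lambda^j$ is large compared to the semicircular noise, whereas a weak multiple of $z^{(j)}$ is of almost no help in recovering $x^{(j)}$. For $c=1$ each term of $X$ is recovered about as soon as it becomes visible. For large $c$ it becomes visible earlier, and is then counted as $n$ free variables.

The lower bounds use the method of \cite[Sections 6 and 7]{Aa}. One works over a subalgebra where operator-valued cumulants can be computed, finds a commutator-like vector orthogonal to the perturbed algebra, and approximates the noise from the bimodule generated by this vector. Related estimates appear in \cite{Sh2,CN}. In our case the orthogonality is only approximate, and we derive it from a bound on cumulants obtained with the quasi-cocycles of Hull and Osin \cite{HO}. The upper bounds use the basic construction in the manner of Christensen \cite{Ch1} and Popa \cite{Po}. The design of the examples borrows from superposition coding \cite{Co} and from the hard phases of statistical inference \cite{ZK}.

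\section{Review on free Fisher information}

All von Neumann algebras, except for the basic construction in the appendix, carry a faithful normal tracial state $\tau$. Subalgebras are unital, and $E_\cN$ is the trace-preserving conditional expectation onto $\cN$. For a tuple $y=(y_i)$ we write
\[
\norm y^2=\sum_i\norm{y_i}^2,\qquad \dist_2(y,\cN)^2=\sum_i\norm{y_i-E_\cN(y_i)}_2^2.
\]

Let $s_1,\ldots,s_m$ be a standard semicircular family free from $\cA$, and let $P$ be a formal monomial in the $s_l$ with coefficients in $\cA$. For a word $\mathbf l=(l_1,\ldots,l_k)$, $k\geq0$, put
\begin{equation}\label{partial}
\partial_{\mathbf l}P=\sum_{P=P_0s_{l_1}P_1\cdots s_{l_k}P_k}P_0\otimes\cdots\otimes P_k,
\end{equation}
and extend linearly. The conjugate relations for a semicircular family \cite{Voi5} state that
\begin{equation}\label{conjugate}
\tau(s_lP)=(\tau\otimes\tau)(\partial_lP).
\end{equation}
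If $w$ is a self-adjoint $m$-tuple in $\cA$ and $\cN_t=W^*(w+\sqrt t s)$, then the conjugate system of $w+\sqrt ts$ is $t^{-1/2}E_{\cN_t}(s)$ \cite[Cor. 3.9]{Voi5}. Hence the free Fisher information satisfies
\begin{equation}\label{fisher}
t\Phi^*(w+\sqrt ts)=\sum_{l=1}^m\norm{E_{\cN_t}(s_l)}_2^2.
\end{equation}

The next lemma comes from the Fock space model of \cite{Sh1}.

\begin{lemma}\label{fock}
Let $P$ be a polynomial as above, write $\partial_{\mathbf l}P=\sum P_0\otimes\cdots\otimes P_k$, and let $u_0,\ldots,u_k\in\cA$ be unitaries. Then
\[
\Bigl|\sum\tau(u_0P_0)\cdots\tau(u_kP_k)\Bigr|\leq\norm P_2.
\]
\end{lemma}
\begin{proof}
Let $\mathcal H=\bigoplus_{\mathbf l}L^2(\cA)^{\otimes(|\mathbf l|+1)}$, with $\cA$ acting on the left of the first factor, and let $\Omega$ be the vector $1$ in the summand of the empty word. Let $\ell_l$ send $\xi$ in the summand $\mathbf l$ to $1\otimes\xi$ in the summand $(l,\mathbf l)$. Define
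\[
\Psi(P)=\bigl((E_\cA\otimes\cdots\otimes E_\cA)(\partial_{\mathbf l}P)\bigr)_{\mathbf l}\in\mathcal H.
\]
Clearly $\Psi(aP)=a\Psi(P)$ for $a\in\cA$. By (\ref{conjugate}) we have $E_\cA(s_lQ)=(\tau\otimes E_\cA)(\partial_lQ)$ for every polynomial $Q$, and therefore $\Psi(s_lP)=(\ell_l+\ell_l^*)\Psi(P)$. It follows that $\norm{\Psi(P)}^2=\langle\Psi(P^*P),\Omega\rangle=\tau(P^*P)$. The sum in the lemma is the inner product of $\Psi(P)$ with a unit vector.
\end{proof}

\begin{lemma}\label{freelemma}
Let $\cA_1,\cA_2$ be free over a common subalgebra $\cB$, and let $\cB\subset\cN\subset\cA_1$. Then $E_{W^*(\cN,\cA_2)}(y)=E_\cN(y)$ for $y\in\cA_1$.
\end{lemma}
\begin{proof}
The algebra generated by $\cN$ and $\cA_2$ is spanned by $\cN$ and by alternating $E_\cB$-centered words with at least one letter from $\cA_2$. Such words are orthogonal to $\cA_1$.
\end{proof}

We use the $\cD$-valued cumulants $\kappa_k^\cD$ of Speicher \cite{Sp}. If $E_\pi$ and $\kappa_\pi$ denote the expectation and the cumulant nested according to a non-crossing partition $\pi\in NC(k)$, and $\mu$ is the M\"obius function, then
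\begin{equation}\label{momentcumulant}
\kappa_k^\cD=\sum_{\pi\in NC(k)}\mu(\pi,1_k)E_\pi,\qquad
E_\cD(y_1\cdots y_k)=\sum_{\pi\in NC(k)}\kappa_\pi(y_1,\ldots,y_k).
\end{equation}
A self-adjoint family $(s_l)$ is standard semicircular and free from $\cD$ if and only if its only non-zero $\cD$-valued cumulants are $\kappa_2^\cD(s_ld,s_{l'})=\delta_{ll'}\tau(d)1$. If it is free from some $\cA\supset\cD$, then its mixed $\cD$-valued cumulants with $\cA$ vanish \cite{NSS}.

\section{Non-microstates free entropy dimension}\label{dimsection}

Let $w$, $s$ and $\cN_t$ be as in (\ref{fisher}).

\begin{definition}
Put $d_w(t)=m-t\Phi^*(w+\sqrt ts)$ and, as in \cite{CS}, $\delta^\star(w)=\limsup_{t\to0^+}d_w(t)$. For a bounded measurable function $\varphi$ on $(0,1]$ put
\[
\av(\varphi)=\limsup_{\epsilon\to0^+}\frac1{|\log\epsilon|}\int_\epsilon^1\varphi(t)\frac{\mathrm dt}t.
\]
\end{definition}

The following facts are known. The classical counterpart of (a) and (b) is studied in \cite{WV}. The vector in (c) is the one which gives Voiculescu's liberation gradient \cite{Voi6}, cf. \cite[Lemma 7.1]{Aa}.

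\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item[(a)] $d_w(t)=\dist_2(s,\cN_t)^2=t^{-1}\dist_2(w,\cN_t)^2$.
\item[(b)] $\delta^*(w)=\av(d_w)$. In particular $\delta^*(w)\leq\delta^\star(w)$.
\item[(c)] $\sum_l[w_l,s_l]$ is orthogonal to $\cN_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (\ref{fisher}) and from $w_l+\sqrt ts_l\in\cN_t$. The definition of $\chi^*$ gives
\[
\chi^*(w+\sqrt\epsilon s)=\chi^*(w+s)-\frac12\int_\epsilon^1\Phi^*(w+\sqrt ts)\,\mathrm dt,
\]
where $\chi^*(w+s)$ is finite. Inserting this in (\ref{deltadef}) we get (b).

For (c) put $y=w+\sqrt ts$, so that $[w_l,s_l]=[y_l,s_l]$. Let $P=y_{i_1}\cdots y_{i_r}$ and $p_\nu=\tau(y_{i_1}\cdots y_{i_\nu})\tau(y_{i_{\nu+1}}\cdots y_{i_r})$. By (\ref{conjugate}) and traciality,
\[
\sum_l\tau([y_l,s_l]P)=\sum_l\tau(s_l(Py_l-y_lP))=\sqrt t\sum_{\nu=1}^r(p_{\nu-1}-p_\nu)=0.\qedhere
\]
\end{proof}

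\begin{theorem}[\cite{MS}]\label{MStheorem}
If a self-adjoint tuple $z$ generates the group algebra $\CC\Gamma$, then $\delta^*(z)=\beta_1^{(2)}(\Gamma)-\beta_0^{(2)}(\Gamma)+1$.
\end{theorem}

For an infinite group with property (T) both Betti numbers vanish \cite{BV}, so that $\delta^*(z)=1$.

\section{Properties of a Kazhdan group}\label{groupsection}

We quote three results from group theory. The notion of a hyperbolically embedded subgroup is used only through them.

\begin{theorem}\label{groups}
\leavevmode
\begin{enumerate}
\item[(a)] \cite{Ol} Any two non-elementary hyperbolic groups have a common non-elementary hyperbolic quotient.
\item[(b)] \cite[Th. 2.24, Prop. 4.33]{DGO} A non-elementary hyperbolic group $\Gamma$ has a largest finite normal subgroup. If this is trivial, then $\Gamma$ has hyperbolically embedded free subgroups of every finite rank. If $F$ is hyperbolically embedded and $g\notin F$, then $F\cap gFg^{-1}$ is finite.
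\item[(c)] \cite[Th. 1.4]{HO} Let $F$ be hyperbolically embedded in $\Gamma$, and let $\Gamma$ act by linear isometries on a normed space $V$. Every $1$-cocycle $F\to V$ extends to a map $q_0:\Gamma\to V$ such that
\[
\sup_{g,g'\in\Gamma}\norm{q_0(gg')-q_0(g)-gq_0(g')}<\infty.
\]
\end{enumerate}
\end{theorem}

Apply (a) to $\mathbb Z/2*\mathbb Z/3$ and a cocompact lattice in $Sp(2,1)$, and divide by the largest finite normal subgroup. We obtain a non-elementary hyperbolic group $\Gamma$ with property (T) and with no non-trivial finite normal subgroup, generated by elements $a,b$ of orders $2$ and $3$. In $L(\Gamma)$ define
\[
z=(z_1,z_2)=(a,\mathrm i(b-b^{-1})).
\]
Then $\norm z=2$. The three eigenvalues of $b$ give three different eigenvalues of $z_2$, so $b$ is a polynomial in $z_2$ and $z$ generates $\CC\Gamma$.

Fix $n\in\mathbb N$, and use (b) to choose a hyperbolically embedded free subgroup of rank $n+2$,
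\[
F=\Lambda*\langle h_1\rangle*\cdots*\langle h_n\rangle\subset\Gamma,
\]
where $\Lambda$ has rank two. Let $|f|$ be the word length in $F$ with respect to a basis $T$ consisting of $h_1,\ldots,h_n$ and a basis of $\Lambda$. We put
\[
\cD=L(F),\qquad\cB=L(\Lambda),\qquad x_i=h_i+h_i^{-1},\qquad\Sigma=\{a,b,b^{-1}\}.
\]

Regard $(g,h)\in\Gamma\times T$ as an edge from $g$ to $gh$. This makes $\Gamma$ into a forest whose trees are the cosets $gF$. For $g,g'$ in the same coset, let $\langle g,g'\rangle\in\ell^1(\Gamma\times T)$ be the signed sum of the edges on the geodesic from $g$ to $g'$. Its norm is $|g^{-1}g'|$.

\begin{lemma}\label{potential}
There are a map $q:\Gamma\to\ell^1(\Gamma\times T)$ and $C_0\in\mathbb N$ such that
\begin{enumerate}
\item[(i)] $q(g')-q(g)=\langle g,g'\rangle$ whenever $gF=g'F$,
\item[(ii)] $\norm{q(gg')-q(g)}_1\leq C_0$ for $g\in\Gamma$ and $g'\in\Sigma$.
\end{enumerate}
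\end{lemma}
\begin{proof}
Extend the cocycle $f\mapsto\langle1,f\rangle$ to a map $q_0$ by theorem \ref{groups} (c), and call the supremum there $C$. Choose a point $g_o$ in each coset $o$, and put $q(g)=q_0(g_o)+\langle g_o,g\rangle$ for $g\in o$. Then (i) holds, and $\norm{q(g)-q_0(g)}_1\leq C$. The norm in (ii) is therefore at most $3C+\norm{q_0(g')}_1$.
\end{proof}

We now compute the $\cD$-valued cumulants of the elements of $\Sigma$. Let $W_k$ be the set of $(\mathbf g,\mathbf f)\in\Sigma^k\times F^k$ with $g_1f_1\cdots g_kf_k=1$. For such a pair put $u_i=g_1f_1\cdots g_if_i$, so $u_0=u_k=1$. Call $\pi\in NC(k)$ \emph{admissible} if $u_{\min V-1}F=u_{\max V}F$ for each block $V$ of $\pi$, and define
\[
\gamma(\mathbf g,\mathbf f)=\sum_{\pi\text{ admissible}}\mu(\pi,1_k).
\]
Both $|NC(k)|$ and $|\mu(\pi,1_k)|$ are at most $4^k$, so $|\gamma(\mathbf g,\mathbf f)|\leq16^k$.

The expectation $E_\cD$ fixes the elements of $F$ and annihilates all other group elements. Hence $E_\pi(g_1f_1,\ldots,g_kf_k)$ is $1$ for admissible $\pi$ and $0$ otherwise. Also, a cumulant of group elements is zero unless their product lies in $F$. By (\ref{momentcumulant}) we get, for $d_1,\ldots,d_{k-1}\in\CC F$,
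\begin{multline}\label{cumulant}
\kappa_k^\cD(g_1d_1,\ldots,g_{k-1}d_{k-1},g_k)\\
=\sum_{\mathbf f:\,(\mathbf g,\mathbf f)\in W_k}\gamma(\mathbf g,\mathbf f)\,\tau(f_1^{-1}d_1)\cdots\tau(f_{k-1}^{-1}d_{k-1})\,f_k^{-1}.
\end{multline}
The set $W_k$ is in general infinite. The next proposition shows that cancellation leaves only exponentially many terms.

\begin{proposition}\label{length}
If $(\mathbf g,\mathbf f)\in W_k$ and $\gamma(\mathbf g,\mathbf f)\neq0$, then
\[
|f_1|+\cdots+|f_k|\leq C_0k.
\]
\end{proposition}
\begin{proof}
Put $v_i=u_iF$, with indices read modulo $k$. For $\pi\in NC(k)$ let $\pi(i)$ be the cyclic successor of $i$ in its block. Recall from \cite{NS} that the Kreweras complement $\pi^c$ is the largest partition of $\bar1,\ldots,\bar k$ which together with $\pi$ is non-crossing on $1,\bar1,\ldots,k,\bar k$. Dropping the bars, its blocks are the orbits of $i\mapsto\pi(i)-1$. Complementation is a bijection of $NC(k)$, and $\mu(\pi,1_k)=\mu(0,\pi^c)$.

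The gap between two consecutive points of a block of $\pi$ is a disjoint union of intervals $[\min V,\max V]$ with $V\in\pi$. So $\pi$ is admissible exactly when $v_i=v_{\pi(i)-1}$ for all $i$, and we have
\begin{equation}\label{dualsum}
\gamma(\mathbf g,\mathbf f)=\sum_\sigma\mu(0,\sigma),
\end{equation}
summed over those $\sigma\in NC(k)$ on whose blocks $i\mapsto v_i$ is constant.

Fix a coset $o$ for which $I=\{i:v_i=o\}$ is non-empty. Each $\sigma$ in (\ref{dualsum}) is the union of a partition $\sigma'$ of the complement of $I$ and a partition $\sigma''$ of $I$, and $\mu(0,\sigma)=\mu(0,\sigma')\mu(0,\sigma'')$. Say that $\sigma'$ \emph{separates} the points $i<i'$ of $I$ if one of its blocks has points both inside and outside $[i,i']$. Being unseparated defines a partition $\rho\in NC(I)$, and $\sigma'\cup\sigma''$ is non-crossing exactly when $\sigma''\in NC(I)$ and $\sigma''\leq\rho$. Now $\sum_{\sigma''\leq\rho}\mu(0,\sigma'')=0$ unless $\rho$ consists of singletons. Since (\ref{dualsum}) is non-zero, some $\sigma'$ therefore separates all pairs in $I$.

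Let $\sigma$ consist of this $\sigma'$ and the singletons of $I$, and let $\pi$ be the admissible partition with $\pi^c=\sigma$. Then $\pi(i)-1=i$ for $i\in I$. Moreover, different points of $I$ lie in different blocks of $\pi$, because $\pi$ does not cross $\pi^c$.

Put $\alpha_j=q(u_{j-1}g_j)-q(u_{j-1})$, so that $\norm{\alpha_j}_1\leq C_0$. The map $j\mapsto\pi(j)$ permutes each block $V$ of $\pi$, and both $u_{j-1}g_j$ and $u_{\pi(j)-1}$ lie in $v_j$. Hence lemma \ref{potential} (i) gives
\[
\sum_{j\in V}\alpha_j=\sum_{j\in V}\bigl(q(u_{j-1}g_j)-q(u_{\pi(j)-1})\bigr)
=-\sum_{j\in V}\langle u_{j-1}g_j,u_{\pi(j)-1}\rangle.
\]
The $j$'th term on the right is supported on the tree $v_j$. Take for $V$ the block containing a point $i\in I$, and restrict to the edges of the tree $o$. Only the term $\langle u_{i-1}g_i,u_i\rangle$ remains, and it has norm $|f_i|$. As these blocks are disjoint,
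\[
\sum_{i:\,v_i=o}|f_i|\leq\sum_{j=1}^k\norm{\alpha_j|_o}_1.
\]
The vectors $\alpha_j$ do not depend on $o$. Summing over the cosets we conclude that $\sum_i|f_i|\leq\sum_j\norm{\alpha_j}_1\leq C_0k$.
\end{proof}

\begin{corollary}\label{summable}
There is $\eta_0\in(0,1)$ such that
\[
\sum_{k=1}^\infty\eta_0^k\sum_{(\mathbf g,\mathbf f)\in W_k}|\gamma(\mathbf g,\mathbf f)|\,|f_k|\leq1.
\]
\end{corollary}
\begin{proof}
A tuple $\mathbf f$ of total length at most $C_0k$ can be written as a string of $(C_0+1)k$ symbols, each of which is a letter of $T^{\pm1}$, a comma or a blank. The inner sum is thus at most $3^k(2n+6)^{(C_0+1)k}16^kC_0k$.
\end{proof}

\section{Estimates with respect to $\cD$}

Let $s_1,\ldots,s_{n+2}$ be a standard semicircular family free from $L(\Gamma)$, and let $0\leq\eta\leq\eta_0$. Put $z_l=0$ for $l>2$ and
\[
y_l=\eta z_l+s_l,\qquad l=1,\ldots,n+2.
\]
Let $\mathcal P$ be the algebra of formal polynomials in the $y_l$ with coefficients in $\CC F$. Traces and norms of polynomials are taken after evaluation. Fix $i\in\{1,\ldots,n\}$ and write $h=h_i$. Let $\nabla:\mathcal P\to\mathcal P\otimes\mathcal P$ be the derivation which vanishes on the $y_l$ and on $T\setminus\{h\}$, and satisfies
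\[
\nabla h=h\otimes1,\qquad\nabla h^{-1}=-1\otimes h^{-1}.
\]
For $f\in F$, $\nabla f$ is a sum of at most $|f|$ terms $\pm f'\otimes f''$ with $f',f''\in F$ and $f'f''=f$. Since $\nabla1=0$, this implies
\begin{equation}\label{haar}
(\tau\otimes\tau)(\nabla d)=0,\qquad d\in\CC F.
\end{equation}

\begin{proposition}\label{closable}
$|(\tau\otimes\tau)(\nabla P)|\leq\norm P_2$ for all $P\in\mathcal P$.
\end{proposition}
\begin{proof}
Write $E=E_\cD$, and for a word $\mathbf l=(l_1,\ldots,l_k)$ with $k\geq1$ put
\[
\kappa_{\mathbf l}(d_1,\ldots,d_{k-1})=\kappa_k^\cD(y_{l_1}d_1,\ldots,y_{l_{k-1}}d_{k-1},y_{l_k}).
\]
This equals $\eta^k\kappa_k^\cD(z_{l_1}d_1,\ldots,z_{l_k})$, plus the scalar $\delta_{l_1l_2}\tau(d_1)$ if $k=2$. By (\ref{cumulant}) it lies in $\CC F$ when the $d_j$ do. Hence $E(\mathcal P)\subset\CC F$.

We claim that
\begin{multline}\label{leibniz}
\nabla E(P)=(E\otimes E)(\nabla P)\\
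+\sum_{\mathbf l}\sum E(P_0)\,\nabla\bigl(\kappa_{\mathbf l}(E(P_1),\ldots,E(P_{k-1}))\bigr)\,E(P_k),
\end{multline}
where $\mathbf l$ runs over the non-empty words and $\partial_{\mathbf l}P=\sum P_0\otimes\cdots\otimes P_k$. Since $y_l-s_l\in L(\Gamma)$, we may compute $\partial_{\mathbf l}$ by (\ref{partial}) with $y$ in place of $s$.

It suffices to consider $P=d_0y_{j_1}d_1\cdots y_{j_r}d_r$ with $d_\nu\in F$. Expand $E(P)$ by (\ref{momentcumulant}). The term of $\pi\in NC(r)$ is a product of two kinds of factors: the coefficients $d_\nu$ which do not lie between two points of a block, and one cumulant for each outer block of $\pi$. Apply the Leibniz rule to this product. The partitions for which $d_\nu$ is such a factor are the unions of a partition to the left and a partition to the right of $d_\nu$. So the terms where $\nabla$ acts on a coefficient add up to $(E\otimes E)(\nabla P)$. A choice of an outer block is a factorization $P=P_0y_{l_1}P_1\cdots y_{l_k}P_k$, and summing over the remaining blocks replaces each $P_\nu$ by $E(P_\nu)$. This gives the last term of (\ref{leibniz}).

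Apply $\tau\otimes\tau$ to (\ref{leibniz}). The left-hand side becomes $0$ by (\ref{haar}), and the first term on the right becomes $(\tau\otimes\tau)(\nabla P)$. In the last term $\nabla$ annihilates the scalar part of $\kappa_{\mathbf l}$. Each element of $\Sigma$ occurs in exactly one $z_l$, with a coefficient of modulus one. By (\ref{cumulant}), each $(\mathbf g,\mathbf f)\in W_k$ therefore contributes at most $|f_k|$ expressions of the form
\[
\eta^k\gamma(\mathbf g,\mathbf f)\sum\tau(P_0f')\,\tau(f_1^{-1}P_1)\cdots\tau(f_{k-1}^{-1}P_{k-1})\,\tau(f''P_k),
\]
up to factors of modulus one. By lemma \ref{fock} the last sum has modulus at most $\norm P_2$. Now use corollary \ref{summable}.
\end{proof}

From $\nabla$ we obtain a vector which is almost orthogonal to the perturbed algebra. As in \cite[Section 7]{Aa}, the bimodule it generates is large enough to approximate the noise.

\begin{proposition}\label{noise}
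Let $0\leq\eta\leq\eta_0$ and $\sigma>0$, and put
\[
\cN=W^*(\cB,\ \eta z_1+s_1,\ \eta z_2+s_2,\ x_1+\sigma s_3,\ldots,x_n+\sigma s_{n+2}).
\]
Then $\norm{E_\cN(s_{i+2})}_2\leq R^{-1/2}+\sigma R^2$ for $i=1,\ldots,n$ and all $R\in\mathbb N$.
\end{proposition}
\begin{proof}
Write $S=s_{i+2}$ and $h=h_i$. Let $P\in\mathcal P$ be a polynomial in the elements of $\Lambda$ and the other displayed generators of $\cN$. Let $\sum P'\otimes P''$ be obtained by cutting $P$ at each occurrence of $x_i+\sigma S$. Then
\[
\partial_{i+2}P=\sigma\sum P'\otimes P'',\qquad
\nabla P=\sum(P'h\otimes P''-P'\otimes h^{-1}P'').
\]
For $r\geq1$, (\ref{conjugate}) and traciality give
\[
\tau\bigl((h^rSh^r-h^{r-1}Sh^{r-1})P\bigr)=\sigma(\tau\otimes\tau)\bigl(h^{r-1}(\nabla P)h^r\bigr).
\]
On the other hand
\[
h^{r-1}(\nabla P)h^r=\nabla(h^{r-1}Ph^r)-(\nabla h^{r-1})Ph^r-h^{r-1}P\,\nabla h^r.
\]
Under $\tau\otimes\tau$ the first term is bounded by $\norm P_2$, by proposition \ref{closable}. The other two are bounded by $(r-1)\norm P_2$ and $r\norm P_2$. The polynomials $P$ are dense in $L^2(\cN)$, so
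\[
\norm{E_\cN(h^rSh^r-h^{r-1}Sh^{r-1})}_2\leq2r\sigma.
\]
Hence $\norm{E_\cN(h^rSh^r-S)}_2\leq\sigma R^2$ for $0\leq r<R$. These $R$ vectors $h^rSh^r$ are orthonormal, so their mean has norm $R^{-1/2}$. The proposition follows.
\end{proof}

\section{$\delta^*$ for large $c$}\label{largesection}

Let $G$ be the free product of copies $\Gamma_0,\Gamma_1,\ldots$ of $\Gamma$, amalgamated over $\Lambda$. Denote by $z^{(j)}$ and $x^{(j)}$ the copies in $L(\Gamma_j)$ of $z$ and $x=(x_1,\ldots,x_n)$. For $0<\lambda\leq\frac12$ and $c>0$ define
\begin{equation}\label{example}
A=z^{(0)},\quad B=\sum_{j=1}^\infty\lambda^jz^{(j)},\quad X=\sum_{j=1}^\infty\lambda^jx^{(j)},\quad w(c)=(A,B,cX).
\end{equation}
The series converge in norm, and the algebra generated by the $(n+4)$-tuple $w(c)$ does not depend on $c$. From now on $\cM=L(G*\mathbb F)$, where $\mathbb F$ is a free group with one generator for each semicircular variable we need.

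\begin{lemma}\label{irreducible}
$\cB'\cap\cM=\CC$. In particular $L(G)$ is a $II_1$-factor.
\end{lemma}
\begin{proof}
Being torsion-free, $F$ is malnormal in $\Gamma$ by theorem \ref{groups} (b), and hence so is its free factor $\Lambda$. Also, $\Lambda$ is malnormal in $\Lambda*\mathbb F$. The group $G*\mathbb F$ is the amalgam over $\Lambda$ of $\Lambda*\mathbb F$ and the $\Gamma_j$, so by the normal form theorem $\Lambda$ is malnormal in $G*\mathbb F$. An element with finite orbit under conjugation by $\Lambda$ thus lies in $\Lambda$. It is then trivial, because $\Lambda$ is free of rank two.
\end{proof}

\begin{proposition}\label{lower}
For each $\lambda$ we have $\liminf_{c\to\infty}\delta^*(w(c))\geq n$.
\end{proposition}
\begin{proof}
Let $s^A,s^B,s^X$ be the semicircular tuples added to $A$, $B$ and $cX$, and let $\cN_t$ be the resulting algebra. Given $0<t\leq1$, choose $j\geq1$ such that $\eta=\lambda^j/\sqrt t$ lies in $(\lambda\eta_0,\eta_0]$. Put
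\[
\sigma=\frac{\sqrt t}{c\lambda^j}<\frac1{c\lambda\eta_0},\qquad
\cN=W^*(\cB,\ \eta z^{(j)}+s^B,\ x^{(j)}+\sigma s^X).
\]
The algebras $\cA_1=W^*(\Gamma_j,s^B,s^X)$ and $\cA_2=W^*((\Gamma_i)_{i\neq j},s^A)$ are free over $\cB$, and $\cN_t\subset W^*(\cN,\cA_2)$. By lemma \ref{freelemma} we have $\norm{E_{\cN_t}(s_i^X)}_2\leq\norm{E_\cN(s_i^X)}_2$. So lemma \ref{basic} (a) and proposition \ref{noise} give
\[
d_{w(c)}(t)\geq n-n\Bigl(R^{-1/2}+\frac{R^2}{c\lambda\eta_0}\Bigr)^2.
\]
The right-hand side does not depend on $t$, and is thus a lower bound for $\delta^*(w(c))$. Let $c\to\infty$ and then $R\to\infty$.
\end{proof}

\section{$\delta^*$ for small $c$}

The first two results hold for an arbitrary von Neumann subalgebra $\cN\subset\cM$.

\begin{lemma}\label{gap}
There is $K\geq1$, depending only on $\Gamma$ and $z$, with the following property. If $\dist_2(z^{(0)},\cN)$ and $\dist_2(z^{(j)},\cN)$ are both at most $\frac1{3K}$, then every tuple $y$ in $L(\Gamma_j)$ satisfies
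\[
\dist_2(y,\cN)\leq\sqrt2K\norm y\dist_2(z^{(0)},\cN).
\]
\end{lemma}
\begin{proof}
Let $e$ be the Jones projection of $\cN$, and let $\Tr$ be the trace on $\langle\cM,e\rangle$ with $\Tr(yey')=\tau(yy')$. In the norm of $L^2(\Tr)$,
\begin{equation}\label{jones}
\norm{[y,e]}_{\Tr}=\sqrt2\dist_2(y,\cN),\qquad y\in\cM.
\end{equation}
Let $\Gamma_j$ act on $L^2(\Tr)$ by conjugation, and let $Q_j$ be the orthogonal projection of the vector $e$ onto the invariant vectors. By property (T), $\norm{Q_j-e}_{\Tr}$ is at most a constant times the largest displacement of $e$ under the two generators of $\Gamma_j$. These are polynomials in $z^{(j)}$, so by (\ref{jones}) we can choose $K\geq1$ such that
\[
\norm{Q_j-e}_{\Tr}\leq\tfrac K2\dist_2(z^{(j)},\cN).
\]
Since $Q_j$ lies in the closed convex hull of the conjugates of $e$, we have $0\leq Q_j\leq1$. For a projection $p$ of finite trace,
\[
\norm{p-Q_j}_{\Tr}^2=\norm{Q_j}_{\Tr}^2+\Tr(p(1-2Q_j)),
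\]
and this is smallest for $p_j=1_{(1/2,1]}(Q_j)$. Comparing with $p=e$ we get
\[
\norm{p_j-e}_{\Tr}\leq K\dist_2(z^{(j)},\cN).
\]
The projection $p_j$ commutes with $L(\Gamma_j)$, and in particular with $\cB$.

By hypothesis $p_0$ and $p_j$ are within $\frac13$ of the unit vector $e$. So their traces lie in $[\frac49,\frac{16}9]$, and they are not orthogonal, because $\norm{p_0-p_j}_{\Tr}^2\leq\frac49$. Lemma \ref{irreducible} and theorem \ref{central} now give $p_0=p_j$. Hence $[y,e]=[y,e-p_0]$ for $y\in L(\Gamma_j)$, and the lemma follows from (\ref{jones}).
\end{proof}

\begin{proposition}\label{cutout}
Let $\lambda\leq\frac1{24K}$, and suppose that $\dist_2(A,\cN)$ and $\dist_2(B,\cN)$ are at most $r$, where $r\leq\frac1{3K}$. There is $\rho\in\{0,\lambda,\lambda^2,\ldots\}$ with $\rho\leq8Kr$ such that
\[
\dist_2(B,\cN)\leq6K\lambda r+4\rho,\qquad
\dist_2(X,\cN)\leq\sqrt n\,(6K\lambda r+4\rho).
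\]
In particular $\dist_2(X,\cN)\leq33K\sqrt n\,r$.
\end{proposition}
\begin{proof}
Let $J$ be the least $j\geq1$ with $\dist_2(z^{(j)},\cN)>\frac1{3K}$, and put $\rho=\lambda^J$. If there is no such $j$, put $J=\infty$ and $\rho=0$. Since $\norm z=2$ and $\norm x=2\sqrt n$, lemma \ref{gap} gives
\[
\dist_2(z^{(j)},\cN)\leq3Kr,\qquad\dist_2(x^{(j)},\cN)\leq3K\sqrt n\,r
\]
for $j<J$. Estimating the terms with $j\geq J$ in (\ref{example}) by their norms, we obtain the two inequalities. If $J<\infty$, we isolate the $J$'th term of $B$ and find
\[
\frac\rho{3K}\leq\dist_2(\lambda^Jz^{(J)},\cN)\leq r+6K\lambda r+4\lambda\rho\leq\frac54r+\frac\rho{6K}.
\]
Thus $\rho\leq8Kr$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $\lambda\leq\frac1{24K}$ and $\cN_t=W^*(w(1)+\sqrt ts)$. For small $t$, proposition \ref{cutout} applies to $\cN_t$ with $r=\sqrt{2t}$. Then $\rho\leq\psi(t)$, where $\psi(t)$ is the largest integral power of $\lambda$ not exceeding $8K\sqrt{2t}$. Since $\cN_t$ contains $A+\sqrt ts^A$, we also have $\dist_2(A,\cN_t)^2\leq t\,d_A(t)$. By lemma \ref{basic} (a),
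\[
d_{w(1)}(t)\leq d_A(t)+(n+1)\Bigl(144K^2\lambda^2+32\frac{\psi(t)^2}t\Bigr).
\]

We have $\psi=\lambda^j$ on the interval $[t_j,\lambda^{-2}t_j)$, where $t_j=\lambda^{2j}/(128K^2)$. With respect to $\mathrm dt/t$ this interval has measure $2|\log\lambda|$, and the integral of $\psi(t)^2/t$ over it is at most $128K^2$. So $\av(\psi^2/t)\leq64K^2/|\log\lambda|$. Moreover $\av(d_A)=\delta^*(z)=1$ by theorem \ref{MStheorem}. Lemma \ref{basic} (b) yields
\[
\delta^*(w(1))\leq1+(n+1)K^2\Bigl(144\lambda^2+\frac{2048}{|\log\lambda|}\Bigr).
\]
Choose $\lambda$ so small that this is at most $1+\epsilon$. By proposition \ref{lower} we can then choose $c$ with $\delta^*(w(c))\geq n-\epsilon$.
\end{proof}

\section{$\delta^*$ for a non-self-adjoint random variable}

Take $n=5$ and $\lambda=\frac1{24K}$, so that $w=w(c)$ has nine entries. We place them in a pair of $k\times k$ matrices, where $k=11$. Let $e_{ij}$ be the matrix units of $M_k$, and let $\tr$ be the normalized trace. Define $H=(H_1,H_2)$ by
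\[
H_1=\sum_{j=2}^k(e_{1j}+e_{j1}),\qquad H_2=\sum_{j=1}^kje_{jj}.
\]
Let $R_1,\ldots,R_9$ be the rank one projections onto the vectors of an orthonormal basis of $\ker H_1$. Note that $e_{11}R_i=0$.

Give $\mathcal V=(M_k^{sa})^2$ the inner product $\tr(U^1V^1)+\tr(U^2V^2)$, and let
\[
\mathcal V_0=\{(\mathrm i[h,H_1],\mathrm i[h,H_2]):h\in M_k^{sa}\}.
\]
Since $H$ generates $M_k$, this subspace has dimension $k^2-1$. Its orthogonal complement is the kernel of the map
\[
\Theta(U)=[H_1,U^1]+[H_2,U^2].
\]
The orthonormal vectors $U_i=(\sqrt kR_i,0)$, $i\leq9$, lie in this kernel. Complete them to an orthonormal basis $(U_\alpha)_{\alpha=1}^{2k^2}$ of $\mathcal V$ which contains a basis $(U_\alpha)_{\alpha\in I}$ of $\mathcal V_0$.

Put $w_\alpha=0$ for $\alpha>9$, and let $(s_\alpha)$ be a standard semicircular family in $\cM$, free from $L(G)$. For $L\geq1$ define two pairs in $M_k\otimes\cM$ by
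\[
\tilde w=LH\otimes1+\frac1k\sum_\alpha U_\alpha\otimes w_\alpha,\qquad
\tilde s=\frac1k\sum_\alpha U_\alpha\otimes s_\alpha.
\]
We have $k^{-2}\sum_\alpha U_\alpha^lYU_\alpha^{l'}=\delta_{ll'}\tr(Y)1$ for $Y\in M_k$. By the criterion following (\ref{momentcumulant}), $\tilde s$ is therefore a standard semicircular pair free from $M_k\otimes L(G)$.

The $e_{jj}$ are polynomials in $\tilde w_2/L=H_2$, and $e_{11}(\tilde w_1/L)e_{jj}=e_{1j}$ for $j\geq2$. So all matrix units are polynomials in $\tilde w/L$, with coefficients independent of $L$. Furthermore $R_i\tilde w_1R_i=k^{-1/2}R_i\otimes w_i$. Hence the unital $*$-algebra generated by
\[
Z(c,L)=\tilde w_1+\mathrm i\tilde w_2
\]
is $M_k\otimes\CC\langle A,B,X\rangle$, for all $c$ and $L$.

\begin{proposition}\label{matrix}
For every $c>0$,
\begin{align}
\liminf_{L\to\infty}k^2\delta^*(Z(c,L))&\geq k^2-1+\delta^*(w(c)),\label{matrixlower}\\
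\limsup_{L\to\infty}k^2\delta^\star(Z(c,L))&\leq k^2+3+5(66Kc)^2.\label{matrixupper}
\end{align}
\end{proposition}
\begin{proof}
Below $t$ is small, and the implied constants may depend on $c$ but not on $t$ or $L$. Put $\tilde\cN_t=W^*(\tilde w+\sqrt t\tilde s)$.

Evaluating the polynomials for the matrix units at $(\tilde w+\sqrt t\tilde s)/L$, we see that the unit ball of $M_k$ is within $O(\sqrt t/L)$ of $\tilde\cN_t$ in operator norm. By \cite[Th. 4.3]{Ch2}, a near inclusion of an injective von Neumann algebra into a von Neumann algebra, with constant $\theta<10^{-2}$, is implemented by a unitary in the algebra they generate which is within $150\theta$ of $1$. We get a self-adjoint $h\in M_k\otimes\cM$ with $\norm h=O(\sqrt t/L)$ such that, for $u=\exp(\mathrm ih)$, the algebra $u\tilde\cN_tu^*$ contains $M_k$. So
\[
u\tilde\cN_tu^*=M_k\otimes\cN
\]
for some $\cN\subset\cM$. The expectations onto $\tilde\cN_t$ and $M_k\otimes\cN$ differ by $O(\sqrt t)$ as operators on $L^2$. By lemma \ref{basic} (a),
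\begin{equation}\label{coordinates}
k^2d_{\tilde w}(t)=\sum_\alpha\dist_2(s_\alpha,\cN)^2+O(\sqrt t).
\end{equation}

We first prove (\ref{matrixlower}). By lemma \ref{basic} (c) the vector
\[
\frac kL\sum_{l=1}^2[\tilde w_l,\tilde s_l]=\sum_{\alpha\in I}\Theta(U_\alpha)\otimes s_\alpha+O(1/L)
\]
is orthogonal to $\tilde\cN_t$. The matrices $\Theta(U_\alpha)$, $\alpha\in I$, are skew-adjoint and linearly independent over $\mathbb R$, hence also over $\CC$. Therefore $\norm{E_\cN(s_\alpha)}_2=O(1/L+\sqrt t)$ for $\alpha\in I$. These indices contribute at least $k^2-1-O(1/L+\sqrt t)$ to (\ref{coordinates}).

Next, $\tilde\cN_t$ is contained in $M_k\otimes W^*(\cN_t,(s_\alpha)_{\alpha>9})$, where $\cN_t$ is generated by $w_i+\sqrt ts_i$, $i\leq9$. Lemma \ref{freelemma}, with amalgamation over $\CC$, gives
\[
\dist_2(s_i,\cN)\geq\dist_2(s_i,\cN_t)-O(\sqrt t),\qquad i\leq9.
\]
So the first nine indices contribute at least $d_w(t)-O(\sqrt t)$. Applying $\av$ to (\ref{coordinates}) we obtain (\ref{matrixlower}).

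For (\ref{matrixupper}) we use that the pair
\[
u(\tilde w+\sqrt t\tilde s)u^*=\tilde w+\sqrt t\tilde s+\mathrm iL[h,H\otimes1]+O(\sqrt t/L)
\]
lies in $M_k\otimes\cN$. The commutator belongs to $\sum_{\alpha\in I}U_\alpha\otimes\cM$. Taking the coefficients of the other $U_\alpha$ we get
\begin{equation}\label{coefficients}
\dist_2(w_\alpha+\sqrt ts_\alpha,\cN)=O(\sqrt t/L),\qquad\alpha\notin I.
\end{equation}
For $\alpha\notin I$ with $\alpha>9$ this says that $\dist_2(s_\alpha,\cN)=O(1/L)$. For $\alpha\leq4$ and large $L$ it shows that proposition \ref{cutout} applies to $\cN$ with $r=2\sqrt t$. Thus $\dist_2(cX,\cN)\leq66Kc\sqrt{5t}$, and (\ref{coefficients}) for $5\leq\alpha\leq9$ gives
\[
\sum_{\alpha=5}^9\dist_2(s_\alpha,\cN)^2\leq5(66Kc)^2+O(1/L).
\]
The remaining $|I|+4=k^2+3$ terms in (\ref{coordinates}) are each at most $1$. This proves (\ref{matrixupper}).
\end{proof}

\begin{proof}[Proof of theorem \ref{single}]
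Choose $c_1>0$ with $5(66Kc_1)^2<\frac13$. By proposition \ref{lower}, choose $c_2$ with $\delta^*(w(c_2))>5-\frac13$. The operators $Z_1=Z(c_1,L)$ and $Z_2=Z(c_2,L)$ generate the same unital $*$-subalgebra of the $II_1$-factor $M_{11}\otimes L(G)$. For large $L$, proposition \ref{matrix} gives
\[
121\,\delta^\star(Z_1)<124+\tfrac13<125-\tfrac13<121\,\delta^*(Z_2).\qedhere
\]
\end{proof}

\appendix
\section{Invariant projections in the basic construction}

Here we prove the uniqueness statement used in lemma \ref{gap}. It is a form of the principle from subfactor theory that multiplicity is bounded by dimension, and is related to the discreteness of intermediate subfactors \cite{Po,Wa}. We include a proof because $\cN$ need not be a factor and need not contain $\cB$.

\begin{theorem}\label{central}
Let $\cB,\cN\subset\cM$ be von Neumann subalgebras with $\cB'\cap\cM=\CC$, and let $e$ be the Jones projection of $\cN$. Two projections in $\cB'\cap\langle\cM,e\rangle$ of trace less than $2$ are either equal or orthogonal.
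\end{theorem}

\begin{lemma}\label{multiplicity}
If $(p_{ij})_{i,j=1}^d$ are non-zero matrix units in $\cB'\cap\langle\cM,e\rangle$, then $\Tr(p_{11})\geq d$.
\end{lemma}
\begin{proof}
We may assume that $\theta=\Tr(p_{11})$ is finite. The normal functional $y\mapsto\Tr(p_{ij}y)$ on $\cM$ is invariant under conjugation by the unitaries of $\cB$. Its density in $L^1(\cM)$ is therefore a scalar, so $\Tr(p_{ij}y)=\delta_{ij}\theta\tau(y)$.

For $y_1,\ldots,y_d\in\cM$ the operator $Y=\sum_{i,j}y_i^*p_{ij}y_j$ is positive. Taking inner products in $L^2(\cM)$ we get
\[
\sum_{i,j}\langle p_{ij}y_j,y_i\rangle=\langle Y1,1\rangle=\Tr(eYe)\leq\Tr(Y)=\theta\sum_i\norm{y_i}_2^2.
\]
So the operator matrix $(p_{ij})$ on $L^2(\cM)^d$ has norm at most $\theta$. But this matrix is $d$ times a non-zero projection.
\end{proof}

\begin{proof}[Proof of theorem \ref{central}]
Let $p,p'$ be two such projections with $pp'\neq0$. By lemma \ref{multiplicity} with $d=1$, both are minimal in $\cB'\cap\langle\cM,e\rangle$. Since they are not orthogonal, they lie in the same type I factor summand of this algebra. The minimal projections of this summand all have trace $\Tr(p)<2$, so by the case $d=2$ of the lemma the summand is one-dimensional. Hence $p=p'$.
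\end{proof}

\end{document}
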